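\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]

\title[Non-negative curvature and isoparametric foliations]{\textbf{Non-negative sectional curvature and isoparametric foliations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C12, 53C40.}
\keywords{Isoparametric hypersurface, non-negative sectional curvature, double of a manifold, Clifford system, Cheeger deformation.}

\begin{document}

\begin{abstract}
An isoparametric hypersurface cuts the unit sphere into two halves. Their doubles are known to carry positive scalar curvature, and positive Ricci curvature when the fundamental group is finite. We construct metrics which have, in addition, non-negative sectional curvature and which still admit an isoparametric foliation. This is done for one of the two doubles in every case, and for both outside two explicit series of FKM-type. The main step is a metric of non-negative curvature on every focal submanifold $M_+$ of FKM-type. It also proves Tang's conjecture that all isoparametric hypersurfaces and focal submanifolds in unit spheres admit non-negative sectional curvature.
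\end{abstract}

\maketitle

\section{Introduction}

A basic problem of Riemannian geometry is to decide which closed manifolds admit a metric of non-negative sectional curvature. Positive scalar curvature survives surgery in codimension at least three, by Schoen-Yau (\cite{SY}) and Gromov-Lawson (\cite{GL}). There is no such principle for sectional curvature, and a manifold obtained by cutting and pasting has to be examined on its own. This paper examines the doubles which come from isoparametric hypersurfaces.

A non-constant smooth function $h$ on a Riemannian manifold is \emph{transnormal} if $|\nabla h|^2$ is a smooth function of $h$. It is \emph{isoparametric} if $\triangle h$ is a function of $h$ as well. The same words apply to the foliation by its level sets.

Let $Y^{n-1}\subset S^n(1)$, $n\geq3$, be a compact connected isoparametric hypersurface. By M\"unzner (\cite{Mu}), it has two focal submanifolds $M_\pm$, of codimensions $m_\pm+1\geq2$, and it separates the sphere into their normal disc bundles $S^n_\pm\cong B(\nu_\pm)$. The doubles
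$$D(S^n_\pm)=S^n_\pm\cup_{id}S^n_\pm\cong S(\nu_\pm\oplus\mathbf 1)$$
are foliated by the two copies of $M_\pm$ and the tubes around them, that is, by the level sets of the last coordinate of $\nu_\pm\oplus\mathbf 1$. We call this the \emph{natural foliation}. Up to diffeomorphism, nothing here depends on the choice of $Y$ within its parallel family. Tang, Xie and Yan (\cite{TXY}, Theorem 1.1) proved the following, by bending the round metric near the minimal member of the family.

\vspace{2mm}
\noindent\textbf{Theorem}\,\,
{\itshape Both $D(S^n_+)$ and $D(S^n_-)$ have a metric of positive scalar curvature with an isoparametric foliation.}
\vspace{2mm}

Peng and Qian (\cite{PQ}) improved scalar curvature to Ricci curvature. For four distinct principal curvatures, which covers all inhomogeneous $Y$, they showed that a double with finite fundamental group has a metric with $\Ric>0$ whose natural foliation is isoparametric. Our aim is to reach sectional curvature.

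To state the result we need the classification. The number $g$ of distinct principal curvatures of $Y$ is $1,2,3,4$ or $6$ (\cite{Mu}).

When $g\leq3$, $Y$ is homogeneous by the work of E. Cartan (\emph{cf.} \cite{CR}).

When $g=6$, $Y$ is homogeneous by \cite{DN} and \cite{Miy}.

When $g=4$, $Y$ is homogeneous or of FKM-type by \cite{CCJ}, \cite{Imm} and \cite{Chi}.

The FKM-type is defined as follows (\cite{FKM}). A \emph{Clifford system} consists of symmetric matrices $P_0,\dots,P_m$ on $\R^{2l}$ with $P_iP_j+P_jP_i=2\delta_{ij}I$. We assume $m\geq1$ and $l\geq m+2$. Put
$$P_p=\sum_{i=0}^mp_iP_i\quad(p\in\R^{m+1}),\qquad \Pi(z)=\big(\langle P_0z,z\rangle,\dots,\langle P_mz,z\rangle\big).$$
The level sets of $|\Pi|$ in $S^{2l-1}$ form an isoparametric family with $(m_+,m_-)=(m,l-m-1)$ and
$$M_+=\{\Pi=0\},\qquad M_-=\{|\Pi|=1\}.$$
For inhomogeneous $Y$ we fix a Clifford system which defines it, and we label the two sides in this way.

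One has $l=k\delta(m)$, where $\delta(1),\dots,\delta(8)=1,2,4,4,8,8,8,8$ and $\delta(m+8)=16\delta(m)$. Every positive integer $k$ occurs. Up to orthogonal conjugation, the system is determined by $m$, $k$ and the index $q$, where $\tr(P_0\cdots P_m)=2q\delta(m)$. Here $q=0$ if $4\nmid m$, and $q\equiv k\pmod 2$ if $4\mid m$.

We call the system \emph{admissible} if $m$ is odd, or if it extends to a Clifford system $P_0,\dots,P_{m+1}$. For even $m$, the matrix $P_{m+1}$ anticommutes with $P_0\cdots P_m$. Hence an extension exists precisely when $\delta(m+1)\mid l$ and $q=0$. So the only systems which are not admissible are those with
\begin{equation}\label{exc}
m\equiv0\ (\mathrm{mod}\ 4)\ \text{ and }\ q\neq0,\qquad\text{or}\qquad m\equiv2\ (\mathrm{mod}\ 8)\ \text{ and }\ k\text{ odd}.
\end{equation}

Our first main result is:

\begin{thm}\label{main}
Let $Y^{n-1}$ be a compact connected isoparametric hypersurface in $S^n(1)$, $n\geq3$.

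(i) $D(S^n_+)$ admits a metric of non-negative sectional curvature and positive scalar curvature for which the natural foliation is isoparametric. This metric has positive Ricci curvature whenever the fundamental group is finite. If $Y$ is homogeneous, the same holds for $D(S^n_-)$.

(ii) If $Y$ is inhomogeneous and its Clifford system is admissible, then $D(S^n_-)$ admits a metric of non-negative sectional curvature and positive Ricci curvature which carries an isoparametric foliation. For this metric the natural foliation is transnormal, and it is isoparametric if $m=3$.
\end{thm}

\begin{rem}
The homogeneous case is a standard application of O'Neill's formula, and the content of the theorem lies in the inhomogeneous case. Two points are left open. First, we do not know whether $D(S^n_-)$ admits non-negative curvature for all the inhomogeneous families in (\ref{exc}). Second, the isoparametric foliation in (ii) is pulled back from $S^m$. For $m>3$ we do not claim that the natural leaves have constant mean curvature.
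\end{rem}

For the series (\ref{exc}) we have a substitute. As recalled in Section 3, a hypersurface of FKM-type is canonically diffeomorphic to $S^m\times M_+$. Let $\iota$ be its involution $(p,z)\mapsto(-p,z)$.

\begin{prop}\label{twisted}
For every Clifford system with $m\geq2$, the twisted double $S^n_-\cup_\iota S^n_-$ admits a metric of non-negative sectional curvature and positive Ricci curvature which carries an isoparametric foliation.
\end{prop}

The difficulty behind these statements is already present in the leaves. Z. Z. Tang conjectured that every isoparametric hypersurface and every focal submanifold in a sphere admits non-negative sectional curvature (see \cite{Ge}, Section 3). This is clear for homogeneous families. Qian, Tang and Yan (\cite{QTY1}) proved it for every $M_-$ of FKM-type, and for $M_+$ when $m=3$; the latter result gives non-negative curvature on $D(S^n_+)$ for $m=3$.

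For general $m$, the obvious candidates on $M_+$ fail. By \cite{QTY2}, Theorems 3.1 and 2.3, the induced metric has some negative curvature except in three low-dimensional cases. Moreover $M_+$, which is an $S^{l-m-1}$ bundle over $S^{l-1}$, is not homotopy equivalent to the product of these spheres unless $l=4$ or $8$. Our second main result confirms the conjecture.

\begin{thm}\label{tang}
Every compact connected isoparametric hypersurface in a unit sphere, and each of its focal submanifolds, admits a metric of non-negative sectional curvature.
\end{thm}

The metric on $M_+$ is explicit: it is a Cheeger deformation (\cite{Che}) of the induced metric along the orbits of $Spin(m+1)$. Such deformations are usually applied to metrics which are already non-negatively curved. Searle and Wilhelm (\cite{SW}) used them to lift almost non-negative curvature from an orbit space. The new point here is that the negative curvature of each plane is bounded by the covariant derivative of a single Killing field, chosen according to the plane. As a result, all negative curvature disappears at a finite time which is independent of $m$ and $l$.

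\section{Geometry of the focal submanifold $M_+$}

In this section we prove Theorem \ref{tang}. We write $\kappa(U,V)=\langle R(U,V)V,U\rangle$ for the unnormalized sectional curvature.

Let $G\subset SO(2l)$ be the group of products of an even number of matrices $P_p$, $p\in S^m$. It is isomorphic to $Spin(m+1)$, and its Lie algebra $\mathfrak g$ is spanned by the $P_iP_j$, $i<j$. The formula $aP_pa^{-1}=P_{a\cdot p}$ defines the covering $G\to SO(m+1)$, and $\Pi(az)=a\cdot\Pi(z)$. In particular $G$ acts isometrically on $M_+$.

The vectors $P_0z,\dots,P_mz$ form an orthonormal basis of the normal space of $M_+\subset S^{2l-1}$ at $z$. The corresponding shape operators are $A_iU=-(P_iU)^{\top}$. By the Gauss equation, the sectional curvature of an orthonormal pair $U,V\in T_zM_+$ is
\begin{equation}\label{gauss}
\mathcal K(U,V):=1+\sum_{i=0}^m\Big(\langle P_iU,U\rangle\langle P_iV,V\rangle-\langle P_iU,V\rangle^2\Big).
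\end{equation}
The following estimate is the key to the paper.

\begin{lem}\label{alg}
For all orthonormal $U,V\in\R^{2l}$, there are orthonormal $u,v\in\R^{m+1}$ such that
$$\mathcal K(U,V)\geq-\langle P_uP_vU,V\rangle^2.$$
\end{lem}

\begin{proof}
Define vectors in $\R^{m+1}$ by
$$a=\tfrac12\big(\Pi(U)-\Pi(V)\big),\qquad b=\big(\langle P_iU,V\rangle\big)_{i=0}^m,\qquad c=\tfrac12\big(\Pi(U)+\Pi(V)\big).$$
Then $\mathcal K(U,V)=1+|c|^2-|a|^2-|b|^2$. Rotating the pair $U,V$ in its plane through an angle $\phi$ fixes $c$ and replaces $(a,b)$ by
$$(\cos2\phi\;a+\sin2\phi\;b,\ -\sin2\phi\;a+\cos2\phi\;b).$$
This changes neither $\mathcal K(U,V)$ nor $\langle JU,V\rangle$ for any skew matrix $J$. The rotation with $\phi=\pi/4$ reverses the sign of $\langle a,b\rangle$, so after a suitable rotation $a\perp b$. As $m+1\geq2$, we can then write $a=\alpha u$ and $b=\beta v$ with $u,v$ orthonormal.

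Put $J=P_uP_v$ and $\lambda=\langle JU,V\rangle$. The matrix $J$ is skew and orthogonal, and it satisfies $P_uJ=P_v$ and $J^TP_uJ=-P_u$. For $W_\pm=U\pm JV$ we get $|W_\pm|^2=2(1\mp\lambda)$ and
$$\langle P_uW_\pm,W_\pm\rangle=\langle P_uU,U\rangle-\langle P_uV,V\rangle\pm2\langle P_vV,U\rangle=2(\alpha\pm\beta).$$
Since $P_u$ is orthogonal,
\begin{equation}\label{FA}
|\alpha+\beta|\leq1-\lambda,\qquad|\alpha-\beta|\leq1+\lambda.
\end{equation}
Squaring and adding gives $\alpha^2+\beta^2\leq1+\lambda^2$. Therefore $\mathcal K(U,V)\geq1-\alpha^2-\beta^2\geq-\lambda^2$.
\end{proof}

\begin{rem}
The inequalities (\ref{FA}) are a Clifford version of the Fujiwara-Algoet conditions (\cite{FA}) for complete positivity of maps of $2\times2$ matrices.
\end{rem}

Next we recall Cheeger's construction, for an arbitrary compact Lie group $G$ acting isometrically on a Riemannian manifold $(M,\langle\,,\rangle)$. Fix a bi-invariant metric $Q$ on $G$. Let $\xi^*$ be the Killing field of $\xi\in\mathfrak g$, and define $\mu:T_zM\to\mathfrak g$ by $Q(\mu U,\xi)=\langle U,\xi^*\rangle$. For $t>0$ give $M\times G$ the metric $\langle\,,\rangle+t^{-1}Q$. The map
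$$M\times G\to M,\qquad(z,a)\mapsto a^{-1}z,$$
is the quotient by the free isometric action $b(z,a)=(bz,ba)$. It is thus a Riemannian submersion for a unique metric $\langle\,,\rangle_t$ on $M$, which is again $G$-invariant.

The horizontal vectors at $(z,e)$ are the vectors $\hat U=(U,-t\mu U)$, and $\hat U$ projects to $U_t=U+t(\mu U)^*$. So $U\mapsto U_t$ is an automorphism of $T_zM$, and
\begin{equation}\label{metric}
\langle U_t,\,\cdot\,\rangle_t=\langle U,\,\cdot\,\rangle.
\end{equation}
If $h$ is a $G$-invariant function, then $\mu(\nabla h)=0$. By (\ref{metric}), the gradient of $h$ and its length do not depend on $t$.

The computation in the next proof is the curvature formula of Cheeger and M\"uter (\emph{cf.} \cite{Zil}). We give it in full because the constants matter.

\begin{lem}\label{cheeger}
Suppose that for every $z\in M$ and all orthonormal $U,V\in T_zM$ there is $\xi\in\mathfrak g$ with
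$$Q(\xi,\xi)=1,\qquad|\xi^*(z)|=1,\qquad\kappa(U,V)\geq-\langle\nabla_U\xi^*,V\rangle^2.$$
Then $\langle\,,\rangle_t$ has non-negative sectional curvature for every $t\geq2$. If $\langle\,,\rangle$ has positive Ricci curvature, then so does $\langle\,,\rangle_t$ for $t\geq 2$.
\end{lem}

\begin{proof}
Every plane in $T_zM$ is spanned by $U_t,V_t$ for some $U,V$ which are orthonormal in the original metric. Extend $\hat V$ to a horizontal field. O'Neill's formula, together with the curvature of a bi-invariant metric, gives
\begin{equation}\label{oneill}
\kappa_t(U_t,V_t)=\kappa(U,V)+\frac{t^3}{4}\big|[\mu U,\mu V]\big|_Q^2+3\big|(\nabla_{\hat U}\hat V)^{vert}\big|^2.
\end{equation}
Choose $\xi$ as in the hypothesis and put $\lambda=\langle\nabla_U\xi^*,V\rangle$. Let $\xi^R$ be the right invariant field of $\xi$ on $G$. The field $\hat\xi=(\xi^*,\xi^R)$ is vertical, and $|\hat\xi|^2=1+t^{-1}$ at $(z,e)$. Since $\nabla_\zeta\xi^R=-\frac12[\zeta,\xi]$ at $e$, we have
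$$-\langle\nabla_{\hat U}\hat V,\hat\xi\rangle=\langle\nabla_{\hat U}\hat\xi,\hat V\rangle=\lambda+s,\qquad s:=\frac t2\,Q([\mu U,\mu V],\xi).$$
By the Cauchy-Schwarz inequality, the second term of (\ref{oneill}) is at least $ts^2$, and the third is at least $\frac{3t}{1+t}(\lambda+s)^2$. For $t\geq2$ both coefficients are at least $2$. Hence
$$\kappa_t(U_t,V_t)\geq-\lambda^2+2s^2+2(\lambda+s)^2=(\lambda+2s)^2\geq0.$$

Now suppose that $\Ric>0$. For each unit vector $U$ there is a unit vector $V\perp U$ with $\kappa(U,V)>0$, and then $\kappa_t(U_t,V_t)>0$ by (\ref{oneill}). As $\kappa_t\geq0$, the Ricci curvature of $\langle\,,\rangle_t$ in the direction $U_t$ is positive.
\end{proof}

We return to $G\cong Spin(m+1)$ acting on $M_+$, and take $Q(\xi,\xi')=-\frac1{2l}\tr(\xi\xi')$.

\begin{prop}\label{Mplus}
For $t\geq2$, the deformation $\langle\,,\rangle_t$ of the induced metric on $M_+$ has non-negative sectional curvature. If $l\geq m+3$, it also has positive Ricci curvature.
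\end{prop}

\begin{proof}
Given orthonormal $U,V\in T_zM_+$, take $\xi=P_uP_v\in\mathfrak g$ from Lemma \ref{alg}. This matrix is orthogonal with $\xi^2=-I$, so $Q(\xi,\xi)=1$ and $|\xi^*(z)|=|\xi z|=1$. Moreover $\langle\nabla_U\xi^*,V\rangle=\langle\xi U,V\rangle$. By (\ref{gauss}), the hypothesis of Lemma \ref{cheeger} holds.

It remains to recall the known Ricci bound for the induced metric (\emph{cf.} \cite{PQ}). We have
$$-\tr A_i=\tr P_i-\langle P_iz,z\rangle-\sum_j\langle P_iP_jz,P_jz\rangle=0.$$
Since $\dim M_+=2l-m-2$, a unit tangent vector $U$ satisfies
$$\Ric(U,U)=2l-m-3-\sum_{i=0}^m|A_iU|^2\geq2(l-m-2).$$
This is positive for $l\geq m+3$.
\end{proof}

We also need the following standard facts on associated bundles, which go back to \cite{Che}.

\begin{lem}\label{assoc}
Let $G$ be any compact connected Lie group with a bi-invariant metric $Q$, and let $H$ be a closed subgroup. Let $H$ act isometrically on a closed manifold $F$ with non-negative sectional curvature and positive Ricci curvature. Give $G\times_HF$ the quotient metric of $G\times F$.

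(a) This metric is $G$-invariant, with non-negative sectional curvature and positive scalar curvature. Its Ricci curvature is positive if $\pi_1(G/H)$ is finite.

(b) The projection onto the normal homogeneous space $G/H$ is a Riemannian submersion with totally geodesic fibers.

(c) An $H$-invariant function on $F$ induces a function on $G\times_HF$ whose gradient has the same length.
\end{lem}

\begin{proof}
(a) The sectional curvature is non-negative by O'Neill's formula. By $G$-invariance it suffices to work at points $(e,x)$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak p$ orthogonally. The horizontal vectors at $(e,x)$ are $(\zeta+\mu U,U)$, with $\zeta\in\mathfrak p$ and $U\in T_xF$, where $\mu$ refers to the action of $H$.

If $U\neq0$, choose $V$ with $\kappa^F(U,V)>0$. Then $(\zeta+\mu U,U)$ and $(\mu V,V)$ span a positively curved horizontal plane. In particular the scalar curvature is positive.

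If $U=0$ and $\zeta\neq0$, then $(\zeta,0)$ lies in a positively curved horizontal plane unless $[\zeta,\mathfrak p]=0$. In that case $[\zeta,\mathfrak h]$ is both contained in and orthogonal to $\mathfrak p$, so $\zeta$ is central. Then $Q(\zeta,\cdot)$ descends to a closed $1$-form without zeros on the compact manifold $G/H$, and $\pi_1(G/H)$ is infinite.

(b) The maps from $G\times F$ onto $G\times_HF$ and onto $G/H$ are Riemannian submersions, hence so is the projection. Its fibers are the quotients of the totally geodesic $H$-invariant submanifolds $aH\times F$.

(c) The gradient of such a function on $G\times F$ is horizontal.
\end{proof}

\noindent\emph{Proof of Theorem \ref{tang}.}
If $Y$ is homogeneous, then $Y$ and $M_\pm$ are homogeneous spaces of a compact group, and we take normal homogeneous metrics. Otherwise $Y$ is of FKM-type. Proposition \ref{Mplus} deals with $M_+$. Since the normal bundle of $M_+$ is trivial, it also deals with $Y\cong S^m\times M_+$.

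Finally, $M_-$ is the disjoint union of the unit spheres of the eigenspaces $E_+(P_p)$, $p\in S^m$. So $M_-\cong Spin(m+1)\times_{Spin(m)}S^{l-1}$, and Lemma \ref{assoc} applies. This last case is Proposition 3 of \cite{QTY1}.\hfill$\Box$

\section{Geometry and topology of the double manifolds}

We now prove Theorem \ref{main} and Proposition \ref{twisted}, treating the two classes of hypersurfaces in turn.

\subsection{Homogeneous hypersurface}

Let $G$ be a compact connected group of isometries of $S^n$ whose orbits are the members of the isoparametric family. Write $M_\pm=G/K_\pm$. As in \cite{TXY}, Section 3.1, the slice theorem gives
$$D(S^n_\pm)\cong G\times_{K_\pm}S^{m_\pm+1},$$
where $K_\pm$ acts by the slice representation and fixes the last coordinate.

Apply Lemma \ref{assoc} with $F$ the round sphere $S^{m_\pm+1}$. This fiber has dimension at least $2$, so $\pi_1(D(S^n_\pm))\cong\pi_1(G/K_\pm)$, and all the curvature assertions follow. The last coordinate $h$ satisfies $|\nabla h|^2=1-h^2$. Its level sets are the orbits of the isometric $G$-action, so $\triangle h$ is a function of $h$. This proves Theorem \ref{main} for homogeneous $Y$.

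\subsection{FKM-type}

Let $Y$ be inhomogeneous. A family with $g=4$ and one multiplicity equal to $1$ is homogeneous (\cite{Tak}). Hence $m\geq2$ and $l\geq m+3$.

Since $\nu_+$ is trivial, $D(S^n_+)\cong M_+\times S^{m+1}$, and the natural foliation is given by a height function of $S^{m+1}$. Take the product of $\langle\,,\rangle_2$ with a round metric. By Proposition \ref{Mplus}, it has non-negative sectional curvature and positive Ricci curvature. The height function is isoparametric on the product. This completes the proof of Theorem \ref{main} (i).

We treat $D(S^n_-)$ in four steps, in which only $m\geq2$ and $l\geq m+2$ are assumed. For $p\in S^m$ and $z\in M_+$ set
$$\Psi(p,z,\theta)=\cos\theta\;z+\sin\theta\;P_pz.$$
The Clifford relations give $\Pi(\Psi(p,z,\theta))=\sin2\theta\;p$. The curves $\theta\mapsto\Psi(p,z,\theta)$, $0\leq\theta\leq\pi/4$, are the normal geodesics from $M_+$ to $M_-$. For some $\theta_0\in(0,\pi/4)$, the map $\Psi(\cdot,\cdot,\theta_0)$ identifies $S^m\times M_+$ with $Y$, and $S^n_-=\{|\Pi|\geq\sin2\theta_0\}$.

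We shall use an elementary fact twice.

\vspace{2mm}
\noindent$(*)$\,\,{\itshape Glue two copies of a disc bundle $B(E)$, using radial collars, by a diffeomorphism of $S(E)$ which is isotopic to the identity. The result is diffeomorphic to the double $S(E\oplus\mathbf 1)$, by a map which preserves the foliation by concentric sphere bundles.}
\vspace{2mm}

\noindent Indeed, one performs the isotopy level by level in a collar of one copy.

\vspace{3mm}
\noindent\textbf{Step 1: Two model spaces.}
Consider
$$N=\{w\in S^{2l-1}:\langle P_1w,w\rangle=\dots=\langle P_mw,w\rangle=0\},\qquad h(w)=\langle P_0w,w\rangle.$$
Thus $N$ is the manifold $M_+$ of the shorter system $P_1,\dots,P_m$. Qian and Tang (\cite{QT}) found that $h$ is isoparametric on $N$ for the induced metric:
\begin{equation}\label{h}
|\nabla h|^2=4(1-h^2),\qquad\triangle h=-4(l-m)h.
\end{equation}
To check this, note that the spherical gradient $2(P_0w-hw)$ is tangent to $N$. Also $N$ is minimal in the sphere, $\dim N=2l-m-1$, and the trace of $P_0$ over $T_wN$ is $(m-1)h$.

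Let $G\cong Spin(m+1)$ be as in Section 2, and let $H\cong Spin(m)$ be the corresponding group of the shorter system. Then $H$ is the stabilizer in $G$ of $e_0=(1,0,\dots,0)\in S^m$, and it preserves $h$. Give $N$ the deformation $\langle\,,\rangle_2$ with respect to $H$. Since $m-1\geq1$ and $l\geq(m-1)+3$, Proposition \ref{Mplus} shows that this metric has non-negative sectional curvature and positive Ricci curvature. By (\ref{metric}), the first equation of (\ref{h}) still holds.

Our two models are
$$T=G\times_HN\qquad\text{and}\qquad S^m\times N,$$
with the metric of Lemma \ref{assoc} and the product metric, respectively. Both have non-negative sectional curvature and positive Ricci curvature. On both, $h$ induces a transnormal function, again denoted by $h$.

Each model has a Riemannian submersion with totally geodesic fibers onto a round $S^m$. Pulling back functions by such a map preserves the length of the gradient and commutes with the Laplacian. So a height function of $S^m$ pulls back to an isoparametric function on each model.

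\vspace{3mm}
\noindent\textbf{Step 2: $T$ is the twisted double.}
The map $[a,w]\mapsto(a\cdot e_0,aw)$ identifies $T$ with
$$\{(p,w)\in S^m\times S^{2l-1}:\Pi(w)\in\R p\}.$$
In this description $h(p,w)=\langle P_pw,w\rangle$ and $\Pi(w)=hp$.

The projection $(p,w)\mapsto w$ maps each of the sets $\{\pm h>0\}$ diffeomorphically onto $S^{2l-1}-M_+$, with inverse $w\mapsto(\pm\Pi(w)/|\Pi(w)|,w)$. It takes level sets of $h$ to level sets of $|\Pi|$. In particular, the sets $\{\pm h\geq\sin2\theta_0\}$ are two copies of $S^n_-$.

On the other hand, $(p,z,\theta)\mapsto(p,\Psi(p,z,\theta))$ is a diffeomorphism from $S^m\times M_+\times(-\frac\pi4,\frac\pi4)$ onto $\{|h|<1\}$. Its inverse is given by
$$\sin2\theta=h(p,w),\qquad z=\frac{\cos\theta\;w-\sin\theta\;P_pw}{\cos2\theta}.$$
So the two copies of $S^n_-$ are joined by the cylinder $|\theta|\leq\theta_0$, whose $\theta$-lines continue the radial collars. The line through $(p,z)$ joins the point $\Psi(p,z,\theta_0)$ of the first copy to the point
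$$\Psi(p,z,-\theta_0)=\Psi(-p,z,\theta_0)$$
of the second. Hence $T\cong S^n_-\cup_\iota S^n_-$, and the level sets of $h$ correspond to the concentric sphere bundles. Together with Step 1, this proves Proposition \ref{twisted}.

If $m$ is odd, then $-I\in SO(m+1)$, so $\iota$ is isotopic to the identity. By $(*)$, $D(S^n_-)\cong T$, and the natural foliation corresponds to the level sets of $h$.

\vspace{3mm}
\noindent\textbf{Step 3: If the system extends, then $D(S^n_-)\cong S^m\times N$.}
Let $S^{l-1}$ be the unit sphere of $E_+(P_0)$. Let $\eta$ be the vector bundle over it with fibers
$$\eta_x=\{y\in E_-(P_0):y\perp P_1x,\dots,P_mx\}.$$

\noindent\textbf{Assertion 1:} $N\cong S(\eta\oplus\mathbf 1)$, and the level sets of $h$ correspond to those of the last coordinate.
\vspace{1mm}

The map $(x,y)\mapsto(x+y)/\sqrt{1+|y|^2}$ is a diffeomorphism from $\eta$ onto $\{h>-1\}\subset N$. It turns $h$ into $(1-|y|^2)/(1+|y|^2)$. So $\{h\geq0\}$ is the disc bundle $B(\eta)$. Its boundary is $M_+$, and its radial lines are the curves $\theta\mapsto\Psi(e_0,z,\theta)$.

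The matrix $J=P_0P_1$ preserves $N$, changes the sign of $h$, and satisfies $J\Psi(e_0,z,\theta)=\Psi(e_0,Jz,-\theta)$. Therefore $N$ consists of two copies of $B(\eta)$ glued by $J|_{M_+}$. This map is isotopic to the identity, because $J$ belongs to the connected group $G$. The assertion follows from $(*)$.

\vspace{2mm}
\noindent\textbf{Assertion 2:} If $P_{m+1}$ extends the system, then $\nu_-\cong S^m\times\eta$ as Euclidean vector bundles.
\vspace{1mm}

Let $x\in M_-$ and $p=\Pi(x)$, so that $x\in E_+(P_p)$. The tangent space $T_xM_-$ is spanned by $E_+(P_p)\cap x^\perp$ and the vectors $P_ux$ with $u\in\R^{m+1}$, $u\perp p$. Hence (\emph{cf.} \cite{FKM})
\begin{equation}\label{normal}
(\nu_-)_x=\{y\in E_-(P_p):y\perp P_ux\ \text{ for all }u\in\R^{m+1},\ u\perp p\}.
\end{equation}
For $p\in S^m$ define the orthogonal matrix
$$\gamma_p=\tfrac12(I+P_pP_{m+1})(I+P_{m+1}P_0).$$
Conjugation by $\gamma_p$ is an isometry of $\mathrm{span}\{P_0,\dots,P_{m+1}\}$ which sends $P_0$ to $P_p$. So $(p,x)\mapsto\gamma_px$ is a diffeomorphism from $S^m\times S^{l-1}$ onto $M_-$.

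For $x\in S^{l-1}$ put $\eta'_x=\{y\in\eta_x:y\perp P_{m+1}x\}$. By (\ref{normal}), $\gamma_p$ maps $\eta'_x$ onto the orthogonal complement of $P_{m+1}\gamma_px$ in $(\nu_-)_{\gamma_px}$. We obtain orthogonal decompositions
$$\eta_x=\eta'_x\oplus\R\,P_{m+1}x,\qquad(\nu_-)_{\gamma_px}=\gamma_p\eta'_x\oplus\R\,P_{m+1}\gamma_px.$$
The required isomorphism is $y+sP_{m+1}x\mapsto\gamma_py+sP_{m+1}\gamma_px$.

\vspace{2mm}
The two assertions give $D(S^n_-)\cong S^m\times S(\eta\oplus\mathbf 1)\cong S^m\times N$. Again the natural foliation corresponds to the level sets of $h$.

\vspace{3mm}
\noindent\textbf{Step 4: The case $m=3$.}
Steps 1--3 prove Theorem \ref{main} (ii), apart from its last assertion. Let $m=3$. Since $\delta(4)=\delta(3)$, the system extends, and we use the model $S^3\times N$.

Every unit element of $\mathfrak h=\mathrm{span}\{P_1P_2,P_1P_3,P_2P_3\}$ has the form $P_uP_v$ with $u,v$ orthonormal. Hence $|\xi^*|^2=Q(\xi,\xi)$ on $N$ for all $\xi\in\mathfrak h$. By (\ref{metric}), the deformation multiplies the metric by $\frac13$ along the $H$-orbits and leaves it unchanged on their orthogonal complement. So it multiplies the volume element by a constant. It does not change $\nabla h$, and therefore it does not change $\triangle h$. By (\ref{h}), $h$ is isoparametric on $S^3\times N$.

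This finishes the proof of Theorem \ref{main}.\hfill$\Box$

\end{document}
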